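\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\jz}{\langle\zeta\rangle}
\newcommand{\jm}{\langle m\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\LARGE Collapse of plane waves for the focusing\\[1ex]
nonlinear Schr\"odinger equation}
\end{center}
\begin{center}
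Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent The plane waves of the focusing nonlinear Schr\"odinger equation on the line are unstable to side-band perturbations. We study where this instability can lead, without using integrability. For each mass-supercritical power, we prove that every plane wave has arbitrarily small perturbations in $H^s(\R)$ which blow up in finite time. The blow-up occurs at a single point, at any prescribed rate in an interval of rates faster than the self-similar one. For every focusing power, we prove that a generic perturbation in $H^s(\R)$ produces an unbounded solution. Both results come from exact solutions which follow a solution of the elliptic modulation equations from an almost constant state to a singularity.
\end{abstract}

\section{Introduction}\label{s:1}

This paper is concerned with the focusing nonlinear Schr\"odinger equation (NLS)
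\begin{equation}\label{e:nls}
\rmi U_t+U_{xx}+|U|^{2\sigma}U=0~,\qquad x\in\R~,
\end{equation}
where $\sigma>0$. The equation is integrable for $\sigma=1$ and mass-critical for $\sigma=2$. Its simplest periodic waves are the \emph{plane waves} $U_0\,\rme^{\rmi(px-\omega t)}$, with $U_0\ne0$ and $\omega=p^2-|U_0|^{2\sigma}$. They are unstable to long-wave disturbances, and we want to know how far this instability can carry a solution.

A phase rotation, a Galilean transformation and a dilation turn any plane wave into $\rme^{\rmi t}$. We therefore set $U=\rme^{\rmi t}(1+V)$, so that
\begin{equation}\label{e:V}
\rmi V_t+V_{xx}+\mathsf F(V)=0~,\qquad \mathsf F(V)=(|1+V|^{2\sigma}-1)(1+V)~.
\end{equation}
Since $\mathsf F$ is $C^1$ and $\mathsf F(0)=0$, the usual contraction argument gives for each $V_0\in H^1(\R)$ a unique maximal solution $V\in C([0,T_*),H^1(\R))$. On compact time intervals it depends continuously on $V_0$ in the supremum norm. By Gronwall's lemma, its $H^1$ norm grows at most exponentially as long as $U$ is bounded.

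For the cubic equation, Gallay and H\u{a}r\u{a}gu\c{s} \cite{GH} proved that small periodic waves, plane waves included, are orbitally stable under perturbations with the same period and Floquet multiplier. They also showed that these waves have a side-band instability in the focusing case, and they left open the nonlinear dynamics of localized perturbations. The spectral theory has since been extended to large waves and to other nonlinearities \cite{DS,AR}. On the stable side, localized perturbations of the cnoidal waves of the Korteweg--de Vries equation were recently treated in \cite{BdR}.

On the unstable side, general arguments show that perturbations leave a small neighborhood of the wave \cite{JLL}, but they say nothing about the later evolution. The results we know beyond that stage use the integrability of the cubic equation. There, a class of rapidly decaying perturbations of a plane wave gives bounded solutions with explicit asymptotics \cite{BM}, while rational solutions describe rogue waves of large amplitude \cite{AAS,Mu}. For $\sigma\ge2$, the side-band instability is expected to end in collapse. The virial method \cite{Gl}, which proves this for solitary waves \cite{BC}, does not apply, because a plane wave has infinite mass and variance. Our first result shows that collapse does occur when $\sigma>2$.

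\begin{Theorem}\label{th:1} {\rm (Collapse)}\\
Let $\sigma>2$ and $\frac12<\gamma<\frac{\sigma}{\sigma+2}$. For any $s\ge1$ and $\delta>0$ there exists $V_0\in H^s(\R)$ with $\|V_0\|_{H^s}\le\delta$ such that the solution of \eqref{e:nls} with initial data $1+V_0$ blows up at a finite time $T_*$. Moreover, for some $C>0$,
\begin{equation}\label{e:rate}
C^{-1}\le \frac{|U(x,t)|}{1+\big(T_*-t+|x|^{1/(1-\gamma)}\big)^{-\gamma/\sigma}}\le C~,\qquad x\in\R~,\quad 0\le t<T_*~.
\end{equation}
\end{Theorem}

\noindent{\bf Remarks}\\
{\bf 1.} Self-similar blow-up corresponds to $\gamma=1/2$, and was constructed near the critical power in \cite{MRS}. The faster regimes \eqref{e:rate}, in which the quantum pressure is negligible, are one-dimensional versions of the quasi-classical collapses found formally by Zakharov and Kuznetsov \cite{ZK}. We know of no earlier construction of such solutions for the focusing equation, with any initial data. For the defocusing equation in high dimensions, blow-up along a solution of the Euler equations was obtained in \cite{MRRS}. The Euler system is hyperbolic there, whereas it is elliptic here.\\[1mm]
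{\bf 2.} The data in Theorem~\ref{th:1} are special, and we do not claim that this blow-up is stable. We do not prove finite-time blow-up for $\sigma=2$, and we do not treat periodic waves of non-constant modulus.

\medskip
Our second result holds for all powers and concerns typical perturbations.

\begin{Theorem}\label{th:2} {\rm (Generic unboundedness)}\\
Let $\sigma>0$ and $s\ge1$. The set of $V_0\in H^s(\R)$ for which the solution of \eqref{e:nls} with initial data $1+V_0$ is unbounded on $\R\times[0,T_*)$ is a dense $G_\delta$ subset of $H^s(\R)$.
\end{Theorem}

Thus waves of arbitrarily large amplitude, known for $\sigma=1$ from the explicit solutions of \cite{AAS}, occur for every focusing power, and bounded solutions are exceptional in the sense of Baire.

The proofs use modulations of length $1/\eps$. These obey, formally, an elliptic system with solutions that emerge from a constant state, as observed by Trubnikov and Zhdanov \cite{TZ}. Over a slow time $T$, the side-band instability amplifies errors by a factor $\rme^{CT/\eps}$. For this reason the system has been justified only for analytic data and short slow times \cite{Ge,Th,DuS}. We need arbitrarily long slow times, so we do not solve a Cauchy problem. We show instead that the linearized equation, with no initial or final condition, has a right inverse whose norm is polynomial in $1/\eps$. The unstable frequencies are controlled by a Carleman estimate, and the oscillating ones by a Morawetz estimate. This follows the philosophy of the solvability theory of operators of principal type \cite{DH}.

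In Section~\ref{s:2} we describe a solution of the modulation equations which connects the plane wave to a collapse. Section~\ref{s:3} turns it into an exact solution and proves Theorem~\ref{th:1}, using the linear theory of Section~\ref{s:4}. Theorem~\ref{th:2} is proved in Section~\ref{s:5}. The Appendix contains the elliptic construction needed in Section~\ref{s:2}.

\section{Parametrization of the modulated wave}\label{s:2}

In the slow variables, which we still call $(x,t)$, equation \eqref{e:nls} reads
\begin{equation}\label{e:sc}
\rmi\eps u_t+\eps^2u_{xx}+|u|^{2\sigma}u=0~.
\end{equation}
The function $u_0=\sqrt\rho\,\rme^{\rmi\phi/\eps}$ solves \eqref{e:sc} up to the error $\eps^2Qu_0$, where $Q=(\sqrt\rho)_{xx}/\sqrt\rho$, provided that
\begin{equation}\label{e:euler}
\rho_t+(\rho v)_x=0~,\qquad \phi_t+\tfrac14v^2=\rho^\sigma~,\qquad v=2\phi_x~.
\end{equation}
Let $m$ be the mass coordinate, $\dd m=\rho\dd x-\rho v\dd t$. We write $D_t=\partial_t+v\partial_x$ for the time derivative at fixed $m$, and we set
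\[
c^2=2\sigma\rho^\sigma~,\qquad r=2c/\sigma~,\qquad K=\rho c~,\qquad \nu=1+2/\sigma~,\qquad \tau=-t~.
\]
Then $K$ is a constant multiple of $r^\nu$, and \eqref{e:euler} becomes $(K^{-1}D_t-\rmi\partial_m)(r+\rmi v)=0$. If $\zeta$ is a complex coordinate with $K\dd\tau+\rmi\dd m=J\dd\zeta$, then
\begin{equation}\label{e:dbar}
K^{-1}D_t-\rmi\partial_m=-2\bar J^{-1}\partial_{\bar\zeta}~.
\end{equation}
So we obtain a solution by prescribing $r+\rmi v$ as a holomorphic function of $\zeta$ and solving the linear equation $\operatorname{div}(K\nabla\tau)=0$, which expresses that $\dd m$ is closed.

Let $\HH=\{\Re\zeta\ge0\}\setminus\{0\}$, and write $\zeta=\zeta_1+\rmi\zeta_2=|\zeta|\rme^{\rmi\theta}$. Put $\jz=(1+|\zeta|^2)^{1/2}$ and $\lambda=|\zeta|/\jz$. We denote by $S^{i,j}$ the space of smooth functions on $\HH$ such that
\[
|\zeta|^l\,|\nabla^lf|\lesssim\lambda^i\jz^j\qquad\hbox{for all } l\ge0~,
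\]
and we call $f$ \emph{elliptic} if in addition $|f|\approx\lambda^i\jz^j$. Fix $a\in(0,1)$, let $r_\infty$ be the value of $r$ at $\rho=1$, and define
\[
r+\rmi v=r_\infty+c_0\,\zeta^{-a}(1+\zeta)^{-12}~.
\]
The argument of the last term stays away from $\pm\pi/2$ near $\zeta=0$. Hence, for a small $c_0>0$, $r$ is positive and elliptic in $S^{-a,0}$. It follows that $\rho\approx\lambda^{-2a/\sigma}$, $c\approx\lambda^{-a}$ and $K\approx\lambda^{-a\nu}$ are elliptic, and that $\rho-1$ and $v$ decay like $\jz^{-12}$.

\begin{Proposition}\label{p:euler}
There exist $\beta>a\nu$ and a solution $\tau\in S^{\beta,1}$ of $\operatorname{div}(K\nabla\tau)=0$, even in $\theta$, positive inside $\HH$ and zero on its boundary, with the following properties. Let $d=\beta-a\nu$.
\begin{enumerate}
\item The function $J=K(\partial_{\zeta_1}\tau-\rmi\partial_{\zeta_2}\tau)$ is elliptic in $S^{d-1,0}$.
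\item Define $m\in S^{d,1}$ by $K\dd\tau+\rmi\dd m=J\dd\zeta$ and $m=0$ on the real axis. Then $\zeta\mapsto(\tau,m)$ is a diffeomorphism of $\HH$ onto $\{\tau\ge0\}\setminus\{(0,0)\}$. One has $\zeta_1\lesssim1+\tau$ and
\begin{equation}\label{e:size}
\tau^{1/\beta}+|m|^{1/d}\approx|\zeta|\quad\hbox{if }|\zeta|\le1~,\qquad \tau+|m|\approx|\zeta|\quad\hbox{if }|\zeta|\ge1~.
\end{equation}
\item As $a$ ranges over $(0,1)$, the ratio $a/\beta$ takes every value in $(0,\frac\sigma{\sigma+2})$.
\end{enumerate}
\end{Proposition}

The proof is given in the Appendix. We recover $x$ and $\phi$ from the closed forms $\dd x=\rho^{-1}\dd m+v\dd t$ and $\dd\phi=\frac v2\dd x+(\rho^\sigma-\frac14v^2)\dd t$. We choose the constants so that $x=0$ on $\{m=0\}$ and $\phi-t\to0$ as $|\zeta|\to\infty$. This gives a smooth solution of \eqref{e:euler} for $t<0$, $x\in\R$. For $|\zeta|\ge1$,
\begin{equation}\label{e:far}
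\phi-t=O(\jz^{-11})\quad\hbox{with all derivatives}~,\qquad \jz\approx|t|+|x|~.
\end{equation}
Since $x=\int_0^m\rho^{-1}\dd m'$, the first relation in \eqref{e:size} gives $\tau+|x|^{\beta/(\beta-a)}\approx|\zeta|^\beta$ for $|\zeta|\le1$. Therefore
\begin{equation}\label{e:rho}
\sqrt\rho\approx1+\big(|t|+|x|^{1/(1-\gamma)}\big)^{-\gamma/\sigma}~,\qquad\gamma=a/\beta~.
\end{equation}

We shall use vector fields and a measure adapted to this solution:
\[
\mu=\lambda^d~,\quad\Theta=\frac\mu K\approx\lambda^\beta~,\quad Z=\mu\partial_m~,\quad T=\Theta D_t~,\quad
\dd\mathsf v=\frac{\dd t\dd m}{\Theta\mu}\approx\frac{\dd\zeta_1\dd\zeta_2}{\lambda^2}~.
\]
By \eqref{e:dbar}, $T$ and $Z$ map $S^{i,j}$ into $S^{i,j-1}$. The local semiclassical parameter is
\[
\hbar=\eps/\Lambda~,\qquad\Lambda=c\mu/\rho\approx\lambda^{-\kappa}~,\qquad\kappa=2a-\beta~.
\]
It tends to zero at the singularity exactly when $\gamma>1/2$. This is where $\sigma>2$ is needed.

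The letter $e$ will stand for any \emph{admissible coefficient}, that is, any function bounded in $S^{0,-2}$ uniformly in $\eps$. The logarithmic derivatives of $\rho,c,\mu,\Theta,\hbar$ along $T$ and $Z$ are admissible. In particular $[T,Z]=eT+eZ$, and the adjoints for $\dd\mathsf v$ are $T^*=-T+e$ and $Z^*=-\Theta Z\Theta^{-1}=-Z+e$.

We also recall H\"ormander's inequality \cite{Ho}: for real $\Phi$ and compactly supported $f$,
\begin{equation}\label{e:hor}
\tfrac12\int\rme^{2\Phi}\,\Delta\Phi\,|f|^2\dd\zeta_1\dd\zeta_2\le\int\rme^{2\Phi}|\partial_{\bar\zeta}f|^2\dd\zeta_1\dd\zeta_2~.
\end{equation}
It follows from $[D^*,D]=\frac12\Delta\Phi$ for $D=\partial_{\bar\zeta}-\Phi_{\bar\zeta}$. Given $g=\lambda^i\jz^j$ and $C_*>0$, the function $\Phi=\frac12\log g+C\theta^2$ satisfies, for $C$ large,
\begin{equation}\label{e:Phi}
\rme^{2\Phi}\approx g~,\qquad\Delta\Phi\ge C_*|\zeta|^{-2}\qquad\hbox{in }\Sigma=\{|\theta|<3\pi/4\}~.
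\end{equation}

\begin{Lemma}\label{l:ell}
Let $\mathbf b\in S^{-1,-1}$ be a real vector field, let $G\in S^{i-2,j-2}$ be real, and let $\eta>0$. Then $\Delta b+\mathbf b\cdot\nabla b=G$ has a real solution $b\in S^{i-\eta,j+\eta}$.
\end{Lemma}

\begin{proof}
Extend $\mathbf b$ and $G$ in the variable $\theta$ to $\Sigma$, keeping the same bounds. Take $\Phi$ as in \eqref{e:Phi} with $g=|\zeta|^2\lambda^{2i-2\eta}\jz^{2j+2\eta}$. For real $f\in C_c^\infty(\Sigma)$, apply \eqref{e:hor} to $\partial_\zeta f$, and then to $f$ with $\Phi-\log|\zeta|$ in place of $\Phi$. This gives
\[
\int\rme^{2\Phi}\big(C_*|\zeta|^{-2}|\nabla f|^2+C_*^2|\zeta|^{-4}f^2\big)\le C\int\rme^{2\Phi}|\Delta f|^2
\]
with an absolute constant $C$. For large $C_*$ we may replace $\Delta f$ by $\Delta f-\operatorname{div}(\mathbf bf)$. Since $\int g^{-1}|\zeta|^4G^2<\infty$, the Hahn--Banach theorem gives a solution in $\Sigma$ with $\int g^{-1}b^2<\infty$. Interior estimates on the discs of center $\zeta\in\HH$ and radius $|\zeta|/2$ conclude the proof.
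\end{proof}

\section{Collapse}\label{s:3}

\subsection{Main result and strategy of proof}

We work in the strip $\Omega=\{-T_0<t<-t_0\}$, where $T_0=\eps^{-1/5}$, in one of two situations:
\begin{itemize}
\item $t_0=0$ and $\kappa>0$;
\item $t_0>0$ is fixed and $\kappa$ is arbitrary.
\end{itemize}
In the second situation $\lambda\approx1$ on $\Omega$, all symbol bounds are understood on $\Omega$, and powers of $\lambda$ may be ignored. In both, $\hbar\lesssim\eps$ and $\jm\lesssim\jz\lesssim T_0\jm$ on $\Omega$.

\begin{Proposition}\label{p:main}
Let $k\ge6$ be an integer. For all small $\eps>0$, equation \eqref{e:sc} has a solution with $\rme^{-\rmi t/\eps}u-1\in C([-T_0,-t_0),H^{k-2}(\R))$ such that $\frac12\sqrt\rho\le|u|\le2\sqrt\rho$ on $\Omega$ and
\[
\big\|\rme^{\rmi T_0/\eps}u(\eps\,\cdot,-T_0)-1\big\|_{H^{k-2}(\R)}\longrightarrow0\qquad\hbox{as }\eps\to0~.
\]
\end{Proposition}

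The proof rests on two facts. To state them we introduce the norms
\[
\|f\|_g^2=\int_\Omega g|f|^2\dd\mathsf v~,\qquad\|f\|_{k,N}=\sum_{j\le k}\|Z^jf\|_{\lambda^{-N}}~.
\]

\noindent{\bf Claim 1:} For every $n$ there is $\psi=\alpha^\eps+\rmi b^\eps/\eps$, with $\alpha^\eps$ and $b^\eps/\Lambda$ real and $O(\eps^2)$ in $S^{3\kappa/2,-12}$, such that $u_a=u_0\rme^\psi$ satisfies
\[
\rmi\eps\partial_tu_a+\eps^2\partial_x^2u_a+|u_a|^{2\sigma}u_a=Eu_a~,\qquad E=O(\eps^n)\hbox{ in }S^{n,-12}~.
\]

The function $u=u_a(1+w)$ solves \eqref{e:sc} if and only if
\begin{equation}\label{e:w}
\LL w=-E(1+w)-|u_a|^{2\sigma}\mathcal N(w)~,
\end{equation}
where $\mathcal N(w)=\mathsf F(w)-2\sigma\Re w$ is smooth and quadratic near $w=0$, and
\begin{equation}\label{e:L}
\LL w=\rmi\eps D_tw+\eps^2(\rho^2w_m)_m+2\eps^2\rho^2\psi_mw_m+c^2\rme^{2\sigma\alpha^\eps}\Re w~.
\end{equation}

\noindent{\bf Claim 2:} For each $k\ge2$ there exist $A>0$ and arbitrarily large numbers $N$, all independent of $n$, with the following property. If $\eps\le\eps_0(N,n)$, then $\LL$ has a real-linear right inverse $\GG$ on $\Omega$ such that
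\[
\|\GG G\|_{k,N-A}+\|T\GG G\|_{k-2,N-A}\le\eps^{-A}\|G\|_{k,N}~.
\]
It is essential that $A$ does not depend on $N$. Claim 2 is proved in Section~\ref{s:4}.

\subsection{Proof of Claim 1}

For $\psi=\alpha+\rmi b/\eps$ a direct calculation gives $E=-E_2+\rmi\eps E_1$, where
\begin{align*}
E_1&=D_t\alpha+(\rho^2b_m)_m+2\rho^2\alpha_mb_m~,\\
E_2&=D_tb-\rho^\sigma(\rme^{2\sigma\alpha}-1)+\rho^2b_m^2-\eps^2\big((\rho^2\alpha_m)_m+\rho^2\alpha_m^2+Q\big)~.
\end{align*}
Insert $(\alpha,b)=\sum_{j\ge1}\eps^{2j}(\alpha_j,b_j)$. At order $\eps^{2j}$ we find
\begin{equation}\label{e:hier}
D_t\alpha_j+(\rho^2\partial_mb_j)_m=f_j~,\qquad D_tb_j-c^2\alpha_j=g_j~,
\end{equation}
where $f_j,g_j$ involve only the previous terms, and $(f_1,g_1)=(0,Q)$. We write $i-$ for an exponent which can be taken as close to $i$ as we wish, and show by induction that
\[
\alpha_j\in S^{2j\kappa-,-13}~,\qquad b_j\in\Lambda S^{2j\kappa-,-12}~.
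\]
We have $\rho^2\Lambda/\mu^2=\Theta^{-1}$ and $\rho^2\Lambda^2/\mu^2=c^2$, and $Q\in c^2S^{2\kappa,-14}$. Hence the induction hypothesis gives $f_j\in\Theta^{-1}S^{2j\kappa-,-15}$ and $g_j\in c^2S^{2j\kappa-,-14}$. Eliminating $\alpha_j$ from \eqref{e:hier}, we obtain
\[
D_t(c^{-2}D_tb_j)+(\rho^2\partial_mb_j)_m=f_j+D_t(c^{-2}g_j)~.
\]
By \eqref{e:dbar}, the left-hand side equals $\rho^2|J|^{-2}(\Delta+\mathbf b\cdot\nabla)b_j$ for some $\mathbf b\in S^{-1,-1}$. Lemma~\ref{l:ell} provides $b_j$, and $\alpha_j=c^{-2}(D_tb_j-g_j)$ then lies in the required class.

If the series is truncated at $j=j_0$, Taylor's formula in $\eps^2$ shows that $\Theta E_1$ and $c^{-2}E_2$ are $O(\eps^{2j_0+2})$ in $S^{j_0\kappa,-12}$. It suffices to take $j_0$ large. \qed

\subsection{Proof of Proposition~\ref{p:main} and Theorem~\ref{th:1}}

Choose $N\ge2A+4$ in Claim 2, and then $n\ge N+2A+2$. Put $N'=N-A$ and $\tn w=\|w\|_{k,N'}+\|Tw\|_{k-2,N'}$. For any $f$,
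\[
\Big|\frac{\dd}{\dd t}\int\lambda^{-N'}|f|^2\frac{\dd m}\mu\Big|\lesssim\int\lambda^{-N'}\big(|f|^2+|Tf|^2\big)\frac{\dd m}{\Theta\mu}~.
\]
We integrate this from a time in $(-T_0,-T_0+1)$, where $\Theta\approx1$, and average over that time. In the coordinate $y=\int_0^m\mu^{-1}\dd m'$ we have $Z=\partial_y$, so Sobolev's inequality also applies. We obtain
\begin{equation}\label{e:sob}
\sup_t\sum_{j\le k-2}\int\lambda^{-N'}|Z^jw|^2\dd y+\sup_\Omega\sum_{j\le k-3}\lambda^{-N'}|Z^jw|^2\lesssim\tn w^2~.
\end{equation}
Now $|u_a|^{2\sigma}$ is bounded in $S^{-2a,0}$, $k\ge6$, and $N+4a\le2N'$. So Leibniz's rule and \eqref{e:sob} give, for small $w$ and $\tilde w$,
\[
\big\||u_a|^{2\sigma}(\mathcal N(w)-\mathcal N(\tilde w))\big\|_{k,N}\lesssim(\tn w+\tn{\tilde w})\,\tn{w-\tilde w}~.
\]
Moreover $\|E\|_{k,N}\lesssim\eps^n$ and $\|Ew\|_{k,N}\lesssim\eps^n\tn w$. Thus $w\mapsto-\GG(E(1+w)+|u_a|^{2\sigma}\mathcal N(w))$ is a contraction of the ball $\tn w\le\eps^{A+1}$. Its fixed point solves \eqref{e:w}.

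The function $u=u_a(1+w)$ has the stated regularity, and $|u|/\sqrt\rho\to1$ uniformly on $\Omega$. By \eqref{e:far} and Claim 1,
\[
\big\|\rme^{\rmi T_0/\eps}u_a(\eps\,\cdot,-T_0)-1\big\|_{H^{k-2}}\lesssim\eps^{-3/2}T_0^{-21/2}=\eps^{3/5}~.
\]
By \eqref{e:sob}, the contribution of $w$ to this norm is $O(\eps^{A+1/2})$. This proves Proposition~\ref{p:main}.

To prove Theorem~\ref{th:1}, choose $a$ such that $a/\beta=\gamma$. Then $\kappa>0$, and we take $t_0=0$ and $k\ge\max(6,s+2)$. For small $\eps$, the function $U(x,t)=\rme^{\rmi T_0/\eps}u(\eps x,\eps t-T_0)$ solves \eqref{e:nls} and has the required initial data. By \eqref{e:rho}, it satisfies \eqref{e:rate} with $T_*=T_0/\eps$. \qed

\section{The linearized equation}\label{s:4}

In this section we prove Claim 2. The exponent $A$ may increase from line to line, but never depends on $N$ or $n$.

\subsection{Reduction to a system}

Write $w=\alpha+\rmi b/\eps$, $q=\rho b_m/c$ and $q^\eps=\rho b^\eps_m/c$. The equation $\LL w=G$ is equivalent to
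\begin{gather}
T\alpha+Zq+(Z\log K+2Z\alpha^\eps)q+2q^\eps Z\alpha=\eps^{-1}\Theta\Im G~,\label{e:s1}\\
D_tb=\mathcal B~,\qquad\mathcal B=\eps^2(\rho^2\alpha_m)_m+c^2\big(\rme^{2\sigma\alpha^\eps}\alpha+2\hbar^2Z\alpha^\eps Z\alpha-2q^\eps q\big)-\Re G~.\label{e:s2}
\end{gather}
Applying $c^{-2}Z$ to \eqref{e:s2}, we obtain a closed system for $W=(\alpha,q)$:
\begin{equation}\label{e:P}
\PP W=F~,\qquad\PP=\PP_1+\RR~,\qquad\PP_1W=\big(T\alpha+Zq~,\ Tq-Z\alpha-\hbar^2Z^3\alpha\big)~,
\end{equation}
with $F=(\eps^{-1}\Theta\Im G,-c^{-2}Z\Re G)$. To describe $\RR$, we set
\[
\langle F,W\rangle=\int_\Omega(F_1q+F_2\alpha)\dd\mathsf v~,\qquad\widehat W=(\alpha,\hbar Z\alpha,q)~.
\]
We say that a differential operator $\RR$ is of \emph{lower order} if
\[
\langle\RR W,W'\rangle=\int_\Omega\sum_{i,j}e_{ij}\widehat W_i\widehat W'_j\dd\mathsf v
\]
with admissible coefficients $e_{ij}$. The operator $\RR$ in \eqref{e:P} is of this type. Indeed, the terms not involving $\psi$ are $(eq,\ e\alpha+eq+e\hbar^2Z\alpha+e\hbar^2Z^2\alpha)$. The others have this form after one integration by parts, because $\alpha^\eps/\hbar$ and $q^\eps/\hbar$ are $O(\eps)$ in $S^{0,-2}$. In particular, for $\eps\le\eps_0(n)$, the bounds on the finitely many derivatives of $e_{ij}$ that we use do not depend on $n$.

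Below, $\RR$ with any subscript denotes an operator of lower order. This class is stable under transposition and under commutation with $Z$, and $\PP_1$ is skew-symmetric modulo lower order. Hence the operator $\PP'$ defined by $\langle\PP W,V\rangle=-\langle\PP'V,W\rangle$ is again of the form $\PP_1+\RR$. Since $(Z-Z\log\Theta)T=TZ-(T\log\mu)Z$, every operator $\PP$ of this form satisfies
\begin{equation}\label{e:comm}
(Z-Z\log\Theta)\PP=\PP Z+\RR_1Z+\RR_0~.
\end{equation}

For a weight $g>0$ we use the dual norms
\[
\|W\|_{X,g}=\|\widehat W\|_g~,\qquad\|F\|_{Y,g}=\sup\{\langle F,W\rangle:\|W\|_{X,1/g}\le1\}~.
\]
By definition,
\begin{equation}\label{e:lot}
\|\RR W\|_{Y,\jz^4g}\le C\|W\|_{X,g}~,
\end{equation}
where $C$ does not depend on $g$. We denote by $\mathcal D$ the set of smooth functions on $\Omega$ which have compact support in $t$ and decay exponentially in $m$ with all their derivatives.

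\subsection{High frequencies}

We begin with the multiplier. From now on, constants written $C$ do not depend on the parameter $L$ of the next lemma, while those written $C_L$, or implied by $\lesssim$ and $\approx$, may do so. We always take $\eps$ small depending on $L$.

\begin{Lemma}\label{l:h}
Let $L$ be a large even integer and $N=(L+1)d$. There is a function $h$ such that $\omega=Zh$ is positive and
\begin{gather}
|Th|+\jz^{-2}|h|\le CL^{-1}\omega~,\label{e:h1}\\
\omega\approx\lambda^N\jm^{-3/2}~,\qquad|h|\lesssim\lambda^N~,\qquad|T\omega|+|Z\omega|+|Z^2\omega|\lesssim\omega~.\label{e:h2}
\end{gather}
\end{Lemma}

\begin{proof}
Let $\vartheta=(\tau/(1+\tau))^{d/\beta}$. By \eqref{e:size}, $\mu$ is comparable to $\min(1,|m|+\vartheta)$, and $|T\vartheta|\le C\vartheta$ where $|m|\le\vartheta$. Let $\chi$ be a smooth cutoff equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. We take $h=h_1+h_2$, with
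\[
h_1=\Big(\int_0^m\langle m'\rangle^{-3/2}\dd m'\Big)^{L+1}~,\qquad h_2=\delta\,\vartheta^Lm\,\chi(m/\vartheta)~.
\]
Then $Th_1=0$ and $\jz^{-2}|h_1|\le CL^{-1}Zh_1$. Where $|m|\le\vartheta/L^2$, we have $Zh_2=\delta\mu\vartheta^L$ and
\[
|h_2|+|Th_2|\le CL\delta\vartheta^L|m|\le CL^{-1}Zh_2~.
\]
Where $\vartheta/L^2\le|m|\le\vartheta$, we have $|h_2|+|Th_2|+|Zh_2|\le C_L\delta Zh_1$. A small $\delta=\delta(L)$ thus gives \eqref{e:h1}. The bounds \eqref{e:h2} are read off from the formulas.
\end{proof}

The next estimate is of Morawetz type \cite{Mo}. The use of a rapidly growing multiplier to absorb lower order terms is familiar from the theory of local smoothing \cite{Do}.

\begin{Lemma}\label{l:mor}
Let $\PP=\PP_1+\RR$, $W\in\mathcal D$ and $F=\PP W$. If $L$ is large, then
\[
\|ZW\|_{X,\omega}^2\le C\,|\langle ZF,hZW\rangle|+C_L\big(\|W\|_{X,\omega}^2+\|F\|_{Y,\omega}^2\big)~.
\]
\end{Lemma}

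\begin{proof}
Let $ZW=(\alpha_1,q_1)$, $x_0=\|W\|_{X,\omega}$, $x_1=\|ZW\|_{X,\omega}$ and $f=\|F\|_{Y,\omega}$. By \eqref{e:h1},
\begin{equation}\label{e:hW}
\|hZW\|_{X,\jz^{-4}\omega^{-1}}\le CL^{-1}x_1~.
\end{equation}
We integrate by parts in
\[
\langle\PP_1ZW,hZW\rangle=\int h\big(T(\alpha_1q_1)+q_1Zq_1-\alpha_1Z\alpha_1-\hbar^2\alpha_1Z^3\alpha_1\big)\dd\mathsf v~.
\]
For the last term we use $\int g\,\alpha_1\partial_y^3\alpha_1\dd y=\frac32\int g_y(\partial_y\alpha_1)^2\dd y-\frac12\int g_{yyy}\alpha_1^2\dd y$ with $g=h\hbar^2/\Theta$. By Lemma~\ref{l:h}, the result is
\[
-\tfrac12\int\omega\big(q_1^2-\alpha_1^2+3\hbar^2(Z\alpha_1)^2\big)\dd\mathsf v~,
\]
up to an error at most $(CL^{-1}+C_L\eps^2)x_1^2$. On the other hand, $\PP_1ZW=ZF+eF+\RR_1ZW+\RR_0W$ by \eqref{e:comm}. Using \eqref{e:lot} and \eqref{e:hW}, we get
\begin{equation}\label{e:m1}
\int\omega\big(q_1^2-\alpha_1^2+3\hbar^2(Z\alpha_1)^2\big)\dd\mathsf v\le2|\langle ZF,hZW\rangle|+CL^{-1}x_1^2+C_L(x_0+f)x_1~.
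\end{equation}

Next, we pair $\PP_1W$ with $\omega(\alpha_1,-q_1)$. Since $\|\PP_1W\|_{Y,\omega}\lesssim f+x_0$,
\[
\Big|\int\omega\big(\alpha_1Tq-q_1T\alpha-\alpha_1^2-q_1^2-\hbar^2\alpha_1Z^2\alpha_1\big)\dd\mathsf v\Big|\lesssim(f+x_0)x_1~.
\]
In the first two terms we move the derivatives off $q$. The second derivatives of $\alpha$ cancel, up to $[T,Z]\alpha$, so these terms are $O(\|q\|_\omega(\|T\alpha\|_\omega+x_1))$. Also $T\alpha=(\PP_1W)_1-q_1$. One more integration by parts in the last term gives
\begin{equation}\label{e:m2}
\int\omega\big(q_1^2+\alpha_1^2-\hbar^2(Z\alpha_1)^2\big)\dd\mathsf v\le C_L\big((f+x_0)(x_0+x_1)+\eps x_1^2\big)~.
\end{equation}
The left-hand side of \eqref{e:m1} plus twice that of \eqref{e:m2} is $\int\omega(3q_1^2+\alpha_1^2+\hbar^2(Z\alpha_1)^2)\dd\mathsf v\ge x_1^2$. The lemma follows.
\end{proof}

\subsection{Low frequencies and solvability}

\begin{Lemma}\label{l:low}
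Let $\PP_0W=(T\alpha+Zq,Tq-Z\alpha)+eW$, where $e$ is a matrix of admissible coefficients. Then $\|W\|_\omega\lesssim T_0^2\|\PP_0W\|_\omega$ for all $W\in\mathcal D$.
\end{Lemma}

\begin{proof}
Let $f=\alpha+\rmi q$. The principal part of $\PP_0W$ is $(T-\rmi Z)f$, so \eqref{e:dbar} gives
\[
|\partial_{\bar\zeta}f|\le C\lambda^{-1}|\PP_0W|+C|\zeta|^{-1}|f|~.
\]
Take $\Phi$ as in \eqref{e:Phi} with $g=\lambda^N\jz^{-3/2}$, and add to it the function $(\zeta_1/T_0)^2$, which is bounded on $\Omega$. Then $\Delta\Phi\ge C_*|\zeta|^{-2}+2T_0^{-2}$. For large $C_*$, \eqref{e:hor} absorbs the term $|\zeta|^{-1}|f|$. Since $|\zeta|^{-2}+T_0^{-2}\ge(T_0\lambda)^{-2}$, we find $\|W\|_g\lesssim T_0\|\PP_0W\|_g$. Finally $g\lesssim\omega\lesssim T_0^{3/2}g$ on $\Omega$.
\end{proof}

\begin{Proposition}\label{p:solv}
Fix $k$, let $L$ be large, and set $g_1=\lambda^N\jm^{3/2}$. For small $\eps$, the equation $\PP W=F$ has a solution, linear in $F$, such that
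\[
\sum_{j\le k}\|Z^jW\|_{X,1/g_1}\le\eps^{-A}\sum_{j\le k}\|Z^jF\|_{Y,1/\omega}~.
\]
\end{Proposition}

\begin{proof}
We prove an estimate for $\PP'$ in negative norms and conclude by duality.

\smallskip\noindent{\bf Step 1: regularization.} Let $B=1+\sqrt\eps Z$ and $\tilde B=\Theta B\Theta^{-1}$, so that $\tilde B^*=1-\sqrt\eps Z$. In the coordinate $y$, the inverses of $1\pm\sqrt\eps Z$ are convolutions with one-sided exponential kernels of mass $1$ and width $\sqrt\eps$. Let $g$ be a fixed weight with $Z\log g$ bounded. For small $\eps$, the operators $B^{-1}$ and $\sqrt\eps ZB^{-1}$ are then bounded in the norms $\|\cdot\|_g$ and $\|\cdot\|_{X,g}$, by a constant independent of $g$. The same holds for $\tilde B^{-1}$ and $\sqrt\eps Z\tilde B^{-1}$ in $\|\cdot\|_g$ and, by duality, in $\|\cdot\|_{Y,g}$. Since $\hbar\lesssim\eps$, duality also gives $\|\tilde B^{-1}F\|_g\lesssim\|F\|_{Y,g}$.

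By \eqref{e:comm}, $\tilde B\PP'=\PP'B+\sqrt\eps(\RR_1Z+\RR_0)$. Moreover $\RR B=\tilde B\RR+\sqrt\eps\RR_2$. By induction,
\begin{equation}\label{e:conj}
\PP'B^{-j}=\tilde B^{-j}\PP'+\sqrt\eps\sum_{l=1}^j\tilde B^{-l}(\RR_{1,l}Z+\RR_{0,l})B^{-j}~,
\end{equation}
where the lower order operators have bounds depending on $j$, but not on $\eps$ or $L$.

Let $V\in C_c^\infty(\Omega)$. Set $W=B^{-k-1}V\in\mathcal D$ and $H=\tilde B^{-k-1}\PP'V$, and put
\[
x_0=\|W\|_{X,\omega}~,\qquad x_1=\|ZW\|_{X,\omega}~,\qquad f=\|H\|_{Y,g_1}+\|ZH\|_{Y,g_1}~.
\]

\noindent{\bf Step 2: high frequencies.} By \eqref{e:conj} and \eqref{e:lot}, $\PP'W=H+H'$ with
\[
\|H'\|_{Y,\jz^4\omega}\le C\sqrt\eps\,(x_0+x_1)~,\qquad\|ZH'\|_{Y,\jz^4\omega}\le C(x_0+x_1)~.
\]
Thus $|\langle ZH',hZW\rangle|\le CL^{-1}(x_0+x_1)x_1$ by \eqref{e:hW}. Since $h^2+\omega^2\lesssim g_1\omega$, we also have $|\langle ZH,hZW\rangle|\lesssim fx_1$. For $L$ large, depending only on $k$, Lemma~\ref{l:mor} yields
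\begin{equation}\label{e:hi}
x_1\lesssim x_0+f~.
\end{equation}

\noindent{\bf Step 3: low frequencies.} Let $W'=B^{-2}W$. Then $\|Z^{i+1}W'\|_\omega\lesssim\eps^{-i/2}x_1$ for $i=0,1,2$. A lower order operator is a combination of $1$, $\eps Z$ and $\eps^2Z^2$ with bounded coefficients. So \eqref{e:conj} with $j=k+3$ gives
\[
\|\PP'W'\|_\omega\lesssim f+\sqrt\eps\,(x_0+x_1)~.
\]
The operator $\PP'$ differs from an operator $\PP_0$ as in Lemma~\ref{l:low} by a combination of $\eps Z$, $\eps^2Z^2$ and $\eps^2Z^3$. Hence $\|(\PP'-\PP_0)W'\|_\omega\lesssim\eps x_1$. Finally, $W-W'=\sqrt\eps(1+B^{-1})B^{-1}ZW$, so that $x_0\lesssim\|W'\|_\omega+\sqrt\eps\,x_1$. Lemma~\ref{l:low} now gives
\[
x_0\lesssim T_0^2\big(f+\sqrt\eps\,(x_0+x_1)\big)~.
\]
Since $T_0^2\sqrt\eps=\eps^{1/10}$, this inequality and \eqref{e:hi} imply $x_0+x_1\lesssim T_0^2f$. As $f\lesssim\eps^{-1/2}\|\tilde B^{-k}\PP'V\|_{Y,g_1}$, we conclude that
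\begin{equation}\label{e:apriori}
\|B^{-k}V\|_{X,\omega}\le\eps^{-1}\|\tilde B^{-k}\PP'V\|_{Y,g_1}~.
\end{equation}

\noindent{\bf Step 4: duality.} By \eqref{e:apriori}, the linear form
\[
\tilde B^{-k}\PP'V\longmapsto-\langle F,V\rangle=-\langle(B^*)^kF,B^{-k}V\rangle
\]
has norm at most $\eps^{-1}\|(B^*)^kF\|_{Y,1/\omega}$. Extend it by zero on the orthogonal complement of its domain. It is then represented by some $\tilde W$, linear in $F$, with $\|\tilde W\|_{X,1/g_1}$ bounded by the same quantity. The function $W=(1-\sqrt\eps Z)^{-k}\tilde W$ solves $\PP W=F$ and satisfies the stated bound.
\end{proof}

We now return to $\LL$. Here $\chi$ is the cutoff used in Lemma~\ref{l:h}.

\begin{Lemma}\label{l:near}
Let $k\ge2$ and $R\ge1$, and let $G$ be supported in $|m|\le R$. There is a solution of $\LL w=G$, linear in $G$, such that for all $R'\ge1$
\[
\|\chi(m/R')w\|_{k,N-A}\le\eps^{-A}RR'^2\|G\|_{k,N}~,\qquad
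\|[\LL,\chi(m/R')]w\|_{k,N}\le\eps^{-A}RR'^{-1/4}\|G\|_{k,N}~.
\]
\end{Lemma}

\begin{proof}
Both $\Theta$ and $\eps c^{-2}\hbar^{-1}$ are bounded symbols. So the right-hand side of \eqref{e:P} satisfies $\|Z^jF\|_{Y,1/\omega}\lesssim\eps^{-1}R\|G\|_{k,N}$ for $j\le k$. Let $(\alpha,q)$ be given by Proposition~\ref{p:solv}, and define
\[
b(t,m)=\int_0^m\frac{cq}{\rho}(t,m')\dd m'-\int_t^{-t_0}\mathcal B(t',0)\dd t'~.
\]
The second equation of \eqref{e:P} says that $D_t(cq/\rho)=\partial_m\mathcal B$. Hence $D_tb=\mathcal B$, and $w=\alpha+\rmi b/\eps$ solves $\LL w=G$.

Put $M=\eps^{-A}R\|G\|_{k,N}$. The functions $Z^j\alpha$ for $j\le k+1$, $Z^jb$ for $1\le j\le k+1$, $\mathcal B$ and $Z\mathcal B$ are bounded by $M$ in the norm with weight $\lambda^{A-N}\jm^{-3/2}$. In particular, the trace of $\mathcal B$ on $m=0$ is controlled. By \eqref{e:size}, $\lambda$ is comparable to a nondecreasing function of $\tau$ and $|m|$. So the Cauchy--Schwarz inequality gives, after increasing $A$,
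\[
|b(t,m)|\le\lambda^{(N-A)/2}\jm^{5/4}M_1(t)~,\qquad\|M_1\|_{L^2(-T_0,-t_0)}\le M~.
\]
This proves the first estimate. It also shows that, on the set $|m|\approx R'$, the norm of $w$ is $O(R'^{7/4}M)$ and those of $Zw,\dots,Z^{k+1}w$ are $O(R'^{3/4}M)$. By \eqref{e:L}, the commutator is supported in that set and has the form $O(R'^{-1})Zw+O(R'^{-2})w$. The second estimate follows.
\end{proof}

\subsection{The far field and proof of Claim 2}

The solution in Lemma~\ref{l:near} need not decay as $|x|\to\infty$. We correct it using the linearization at the plane wave, $\LL_\infty z=\rmi\eps z_t+\eps^2z_{xx}+2\sigma\Re z$. Let $I=(-T_0,-t_0)$.

\begin{Lemma}\label{l:far}
Let $R\ge2$, and let $G\in L^2(I,H^k(\R))$ be supported in $|x|\ge R$. There is a solution of $\LL_\infty z=G$, linear in $G$, such that
\[
\|z\|_{L^2(I,H^k(\R))}+\|z\|_{L^2(I,H^{k+1}(-R/2,R/2))}\le\eps^{-A}\|G\|_{L^2(I,H^k(\R))}~.
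\]
\end{Lemma}

\begin{proof}
By rescaling, it suffices to take $\eps=1$ and to prove a bound polynomial in $|I|$. By linearity and symmetry we may assume that $G$ is supported in $x\ge R$. The Fourier transform of $(\Re z,\Im z)$ satisfies a system of ordinary differential equations with matrix
\[
\begin{pmatrix}0&\xi^2\\2\sigma-\xi^2&0\end{pmatrix}~.
\]
We split the source into low and high frequencies by a smooth cutoff. We may work with complex vectors and take real parts at the end.

At low frequencies we put the matrix in triangular form by a unitary change of basis. Each scalar equation $y'=\ell y+f$ is solved from the left end of $I$ if $\Re\ell\le0$, and from the right end otherwise. This gives a bound $C(1+|I|)^2$ in every Sobolev norm.

At high frequencies the eigenvalues are $\rmi\varpi(\xi)$ with $\varpi=\pm\xi^2(1-2\sigma\xi^{-2})^{1/2}$, and the spectral projections are symbols of order zero. We treat separately the two signs of $\varpi$ and the two signs of $\xi$. For each piece we use Duhamel's formula in the time direction for which $t\varpi'(\xi)\le0$. The bound in $L^2(I,H^k(\R))$ is then immediate. The kernel is $\int\rme^{\rmi(x\xi+t\varpi(\xi))}\pi(\xi)\dd\xi$, with $\pi$ a symbol of order zero. For $x\le-1$, the derivative of the phase has modulus at least $|x|+|t\xi|$, and each integration by parts gains a factor $|x\xi|^{-1}$. So the kernel and all its $x$-derivatives are $O(|x|^{-2})$ there, uniformly in $t$. This gives the second bound.
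\end{proof}

\begin{proof}[Proof of Claim 2]
Let $R$ be a large negative power of $\eps$, to be chosen. Put $\tilde u=\rme^{-\rmi t/\eps}u_a$. In the region $|x|\ge1$, the norm $\|w\|_{k,N}$ is equivalent, up to powers of $\eps$, to the norm of $z=\tilde uw$ in $L^2(I,H^k)$. Moreover
\[
\tilde u\LL w=\LL_\infty z+(|\tilde u|^{2\sigma}-1-E)z+2\sigma\big(|\tilde u|^{2\sigma}\tilde u\Re(z/\tilde u)-\Re z\big)~.
\]
By \eqref{e:far}, the last two terms form a multiplication operator whose coefficients, with $k$ derivatives, are $O(\eps^{-A}|x|^{-11})$.

Given $G$, write $G=G_0+G_\infty$ with $G_0=\chi(x/2R)G$. Let $z$ be given by Lemma~\ref{l:far} for the source $\tilde uG_\infty$, and set $w_1=(1-\chi(2x/R))z/\tilde u$. Then
\[
\LL w_1=G_\infty+G_1+G_2~,\qquad\|G_1\|_{k,N}\le\eps^{-A}\|G\|_{k,N}~,\qquad\|G_2\|_{k,N}\le\eps^{-A}R^{-11}\|G\|_{k,N}~.
\]
Here $G_1$ is the commutator of $\LL_\infty$ with the cutoff. It is supported in $R/4\le|x|\le R/2$, where $z$ has one additional derivative.

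The source $G_0-G_1$ is supported in $|m|\le CR$. Let $w$ be the corresponding solution from Lemma~\ref{l:near}, and put $w_2=\chi(m/R')w$ with $R'\ge2CR$. Then
\[
\|\LL(w_1+w_2)-G\|_{k,N}\le\eps^{-A}\big(R^{-11}+RR'^{-1/4}\big)\|G\|_{k,N}~.
\]
We choose first $R$ and then $R'$, as fixed negative powers of $\eps$, so that the factor on the right is at most $1/2$. A Neumann series then gives an exact right inverse with $\|\GG G\|_{k,N-A}\le\eps^{-A}\|G\|_{k,N}$. The bound on $T\GG G$ follows from the equation \eqref{e:L}, after a last increase of $A$. Since $L$ can be taken arbitrarily large, so can $N$.
\end{proof}

\section{Generic perturbations}\label{s:5}

We prove Theorem~\ref{th:2}. For $M>0$, let $\mathcal U_M$ be the set of $V_0\in H^s(\R)$ for which $|U|$ exceeds $M$ somewhere in $\R\times[0,T_*)$. This set is open by continuous dependence. By Baire's theorem it suffices to show that it is dense.

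We first note that $\mathcal U_M$ contains arbitrarily small data. Fix any $a\in(0,1)$. By \eqref{e:rho}, there is $t_0>0$ such that $\sqrt\rho>2M$ at the point $(x,t)=(0,-2t_0)$. Proposition~\ref{p:main}, applied with this $t_0$, gives the required data.

Now let $V_0\notin\mathcal U_M$, so that the corresponding solution $V$ of \eqref{e:V} is global. Let $\tilde V$ be a solution with arbitrarily small data such that $|1+\tilde V(x_1,t_1)|>M$ at some point. Write $\tilde V_R=\tilde V(\cdot-R,\cdot)$, and let $V^R$ be the solution with data $V_0+\tilde V_R(\cdot,0)$.

Suppose that these data lie outside $\mathcal U_M$ along a sequence $R\to\infty$. Then the solutions $V^R$ are global, and are bounded in $L^\infty$ and in $H^1$ on $[0,t_1]$, uniformly in $R$. Since $\mathsf F$ is locally Lipschitz and $\mathsf F(0)=0$,
\[
|\mathsf F(V+\tilde V_R)-\mathsf F(V)-\mathsf F(\tilde V_R)|\le C\min(|V|,|\tilde V_R|)~.
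\]
The right-hand side tends to zero in $L^1((0,t_1),L^2(\R))$ by dominated convergence. By Gronwall's lemma, $V^R-V-\tilde V_R\to0$ in $L^2(\R)$ at time $t_1$, and by interpolation also in $L^\infty(\R)$. As $V(x_1+R,t_1)\to0$, we get $|1+V^R(x_1+R,t_1)|>M$ for large $R$. This is a contradiction, so $\mathcal U_M$ is dense. \qed

\section*{Appendix: Construction of the collapsing flow}

We prove Proposition~\ref{p:euler}. We use the coordinates $p=\log|\zeta|$ and $\theta$ on the strip $\R\times[-\frac\pi2,\frac\pi2]$. The equation becomes $\mathcal E\tau=\Delta\tau+\nabla\log K\cdot\nabla\tau=0$. The field $\nabla\log K$ is bounded with all its derivatives. It is $O(\rme^{-12p})$ as $p\to+\infty$, and equals $-a\nu(1,\tan a\theta)+O(\rme^{ap})$ as $p\to-\infty$. Let $\mathcal E_0$ be the limiting operator at $-\infty$.

\smallskip\noindent{\bf Existence.} We look for $\tau=\chi_+(p)\rme^p\cos\theta+\tau_1$, where $\chi_+$ is smooth, vanishes for $p<0$ and equals $1$ for $p>1$. Since $K$ is comparable to a function of $p$, Poincar\'e's inequality in $\theta$ gives $\int K\tau_1^2\lesssim\int K|\nabla\tau_1|^2$ under Dirichlet conditions. The Lax--Milgram theorem provides a unique $\tau_1$ of finite energy, which is even in $\theta$. By elliptic estimates, $\tau_1$ and all its derivatives tend to zero as $p\to\pm\infty$. By the maximum principle and Hopf's lemma, $\tau>0$ inside the strip and $\partial_\theta\tau\ne0$ on its boundary.

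\smallskip\noindent{\bf Behavior at the origin.} Let $\ell_1>0$ be the first Dirichlet eigenvalue of $-\partial_\theta^2+a\nu\tan(a\theta)\partial_\theta$, and $g$ its positive eigenfunction. Define $\beta>a\nu$ by $\beta(\beta-a\nu)=\ell_1$. Then $\tau_0=\rme^{\beta p}g$ solves $\mathcal E_0\tau_0=0$, and $\mathcal E\tau_0=O(\rme^{(\beta+a)p})$. For $\tau_2=\rme^{(\beta+a/2)p}(g+\eta g^2)$ we find
\[
\mathcal E_0\tau_2=\rme^{(\beta+a/2)p}\big(c_1g+2\eta g'^2+O(\eta g^2)\big)~,\qquad c_1>0~.
\]
The bracket has a positive lower bound if $\eta>0$ is small. So, for $p$ very negative, $\tau_0-\tau_2$ is a supersolution and $\tau_0+\tau_2$ a subsolution of $\mathcal E$, both comparable to $\tau_0$. The maximum principle gives $\tau\approx\tau_0$ there, and Schauder estimates give $\tau\in S^{\beta,1}$.

As $p_j\to-\infty$, any limit of $\rme^{-\beta p_j}\tau(p+p_j,\theta)$ is a solution of $\mathcal E_0=0$ in the whole strip which is comparable to $\tau_0$. An expansion in eigenfunctions shows that it is a positive multiple of $\tau_0$. Thus, near $p=-\infty$, the vector $\rme^{-\beta p}\nabla\tau$ is close to a multiple of $(\beta g,g')$, with a factor in a compact subset of $(0,\infty)$.

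\smallskip\noindent{\bf Absence of critical points.} The function $f=\partial_p\tau-\rmi\partial_\theta\tau$ satisfies $|(\partial_p+\rmi\partial_\theta)f|\le C|f|$. By the similarity principle \cite{Ve}, it is locally the product of a holomorphic function and a nonvanishing continuous one. So its zeros are isolated and have positive index. On the boundary of a long rectangle $\{|p|\le p_0\}$, $f$ does not take values in $(-\infty,0]$. Indeed, it is imaginary and nonzero on the sides $\theta=\pm\pi/2$, and we have its asymptotic form on the two ends. Hence $f$ has no zeros. Together with the asymptotics, this proves (1).

\smallskip\noindent{\bf The coordinates $(\tau,m)$.} We have $|\nabla m|=|J|\approx\lambda^{d-1}$ in the variable $\zeta$. On the boundary of $\HH$ the gradient of $m$ is tangential, so $|m|\approx|\zeta|^d$ there for $|\zeta|\le1$. By the gradient bound, this remains true for $\theta$ near $\pm\pi/2$. For the other values of $\theta$ we have $\tau\approx|\zeta|^\beta$. The same argument applies at infinity, where $\tau=\zeta_1+o(1)$. This proves \eqref{e:size} and the bound on $\zeta_1$. The map $\zeta\mapsto(\tau,m)$ is thus a proper local diffeomorphism which preserves the boundary. Its target is simply connected, so it is a diffeomorphism. This proves (2).

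\smallskip\noindent{\bf The range of exponents.} The eigenvalue
\[
\ell_1=\min_g\frac{\int\cos^\nu(a\theta)\,g'^2\dd\theta}{\int\cos^\nu(a\theta)\,g^2\dd\theta}
\]
is continuous in $a$. It tends to $1$ as $a\to0$, so that $a/\beta\to0$. As $a\to1$, we take a test function equal to $1$ except within distance $1-a$ of the endpoints. This gives $\ell_1=O((1-a)^{\nu-1})\to0$, so that $a/\beta\to1/\nu=\sigma/(\sigma+2)$. This proves (3). \qed

\end{document}
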